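\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Flat}{Flat}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\title[Frobenius structures on conformal blocks]{Frobenius structures on
conformal blocks for rational conformal field theories}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
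Frobenius structures are constructed, at all but finitely many primes, on
the flat bundles of genus-zero conformal blocks of an arbitrary braided
fusion category. The proof uses the sewing operation on compactified moduli
stacks of spheres with punctures, together with Ocneanu rigidity. The result
is then extended, by means of branched coverings, to the projectively flat
bundles of conformal blocks of an arbitrary modular category in every genus.
Finally, it is deduced that all these connections have nilpotent
$p$-curvature for almost all $p$, and that the four-point functions of every
strongly rational vertex operator algebra are built from $G$-functions.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we show that the differential equations satisfied by the
conformal blocks of any rational conformal field theory have a Frobenius
structure at almost every prime. In particular they are globally nilpotent,
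and they are $G$-connections. We treat every braided fusion category in
genus zero and every modular category in all genera. We assume neither
unitarity nor a realization by Lie theory or by free fields.

These are the arithmetic properties expected of equations that come from
geometry. Etingof and Varchenko \cite{EV} asked whether the local systems
attached to a braided fusion category always come from geometry. We do not
prove geometric origin itself. Our results establish these arithmetic
consequences of it unconditionally, and they reduce the question on curves
to the Bombieri-Dwork conjecture that $G$-connections come from geometry
(see \cite{An}).

The sections are arranged as follows. In Section \ref{prelim}, we describe
the Frobenius pullback of flat bundles and introduce the class of local
systems of Frobenius type. In Section \ref{categories}, we recall the local
systems attached to braided and modular categories, and the facts about
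these categories that we will use. In Section \ref{results}, we state the
main results, postponing the proofs.

In Section \ref{genus0}, we give the proof in genus zero. We encode a ribbon
category by flat bundles on finitely many smooth proper stacks, together
with sewing isomorphisms. Frobenius pullback commutes with sewing, and so it
produces a new braided category with the same fusion rules. There are only
finitely many such categories, and this forces periodicity. In Section
\ref{genusg}, we reduce the case of arbitrary genus to genus zero by writing
a curve as a branched covering of the sphere. In Section \ref{curvature}, we
derive the statements on $p$-curvature and $G$-functions, and in Section
\ref{voa} we apply them to vertex operator algebras.

For Wess-Zumino-Witten models in genus zero, geometric origin is known
through integral formulas \cite{SV}, \cite{BFM}, and global nilpotence then
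follows from a theorem of Katz \cite{Ka}. For general categories, Godfard
constructed Hodge structures on conformal blocks and proved their
semisimplicity \cite{Go1}, \cite{Go2}. The idea of combining Ocneanu
rigidity with the geometry of orbifold compactifications of the moduli
spaces is his. The idea of obtaining a Frobenius structure from the action
of Frobenius pullback on a finite set of connections is taken from the work
of Esnault and Groechenig on rigid connections \cite{EG1}, \cite{EG2}. Their
theorems do not apply directly here, because an individual bundle of
conformal blocks need not be rigid. To our knowledge, the results below were
not previously known for general braided or modular categories.

\section{Preliminaries}\label{prelim}

A \emph{flat bundle} is a vector bundle with an integrable connection. On a
smooth complex variety we identify local systems with flat bundles having
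regular singularities \cite{De}. We regard $\Qb$ as a subfield of $\C$.

\subsection{Frobenius pullback}

Let $p$ be an odd prime, let $q$ be a power of $p$, and let
$W=W(\mathbb{F}_q)$ be the ring of Witt vectors. Let $X$ be a smooth scheme
or Deligne-Mumford stack of finite type over $W$. We write $\hat X$ for its
$p$-adic completion and $\Flat(\hat X)$ for the category of flat bundles on
$\hat X$. Inverting $p$ in the groups of morphisms gives a category
$\Flat(\hat X)[1/p]$. Its spaces of morphisms are finite dimensional over
$W[1/p]$, since a horizontal section is determined by its value at one point
of each component.

Suppose that $f,g:\hat Y\to\hat X$ are $W$-morphisms of smooth formal
schemes which agree modulo $p$. For $E\in\Flat(\hat X)$, parallel transport
gives an isomorphism $f^*E\to g^*E$. In \'etale coordinates $x_1,\dots,x_d$
it is
\begin{equation}\label{taylor}
f^*e\longmapsto\sum_{\alpha\in\mathbb{N}^d}
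\frac{(f^*x-g^*x)^\alpha}{\alpha!}\;g^*(\nabla^\alpha e).
\end{equation}
The series converges for every connection, because
$p^{|\alpha|}/\alpha!$ is integral and tends to zero when $p$ is odd. The
usual identities for Taylor series show that (\ref{taylor}) is horizontal,
independent of the coordinates, transitive, and compatible with tensor
products and pullbacks.

On an affine \'etale chart $U$ of $X$, choose a $W$-morphism
$\phi:\hat U\to\hat U$ lifting the $q$-th power map. By (\ref{taylor}), the
flat bundle $\phi^*E$ is canonically independent of $\phi$. These bundles
therefore glue to a flat bundle $\Phi E$ on $\hat X$. The following lemma is
of a well-known type (cf.\ \cite{EG2}), and we include its proof.

\begin{lem}\label{Phi}
The functor $\Phi$ is $W$-linear. It commutes, coherently, with direct sums,
tensor products, duals, pullbacks, and direct images under finite \'etale
maps. It is fully faithful.
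\end{lem}

\begin{proof}
For a morphism $f$ of charts, the maps $f\circ\phi$ and $\phi\circ f$ agree
modulo $p$. Thus (\ref{taylor}) gives the compatibility with pullbacks, and
its coherence follows from transitivity. If $f$ is finite \'etale, then
$\phi$ lifts uniquely along $f$ and the resulting square is Cartesian. The
other compatibilities are immediate.

For full faithfulness, it is enough to show locally that $e\mapsto\phi^*e$
is a bijection on horizontal sections. Choose \'etale coordinates $x_i$
which are units, and take $\phi^*x_i=x_i^q$. Put
$\vartheta_i=x_i\nabla_{\partial/\partial x_i}$. Every section of $\phi^*E$
has a unique expression $\sum_a x^a\phi^*e_a$ with $0\le a_i<q$, and
\[
\vartheta_i(x^a\phi^*e_a)=x^a\phi^*\bigl((a_i+q\vartheta_i)e_a\bigr).
\]
If $0<a_i<q$, then $q/a_i\in pW$, so the operator $a_i+q\vartheta_i$ is
injective. Hence the section is horizontal if and only if $e_a=0$ for
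$a\ne0$ and $e_0$ is horizontal.
\end{proof}

\subsection{Local systems of Frobenius type}

\begin{defn}\label{type}
Let $S$ be a smooth variety over $\Qb$. A local system on $S(\C)$ is
\emph{of Frobenius type} if the following holds. The variety $S$ and the
corresponding flat bundle $E$ have a model over $\mathcal{O}_K[1/M]$, for
some number field $K$ and integer $M\ge1$. Moreover, for almost every prime
$\p$ of $K$ there are an integer $m\ge1$ and an isomorphism
\begin{equation}\label{frob}
\Phi^m\hat E\cong\hat E\qquad\text{in }\Flat(\hat S)[1/p].
\end{equation}
Here the completions are taken at $\p$. An isomorphism (\ref{frob}) is
called a \emph{Frobenius structure} at $\p$.
\end{defn}

We always discard the ramified primes and those above $2$. The condition
persists when $K$ or $M$ is enlarged, since the functor $\Phi$ for a larger
residue field is the base change of a power of the original one.

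\begin{lem}\label{closure}
\textup{(a)} Local systems of Frobenius type are closed under direct sums,
duals, pullbacks by $\Qb$-morphisms, and direct images under finite \'etale
maps.

\textup{(b)} A direct summand of a local system of Frobenius type is of
Frobenius type.

\textup{(c)} Let $Y$ be an open subset of a vector bundle over $S$ which
meets every fiber, and let $\pi:Y\to S$ be the projection. If $\pi^*A$ is of
Frobenius type, then so is $A$.
\end{lem}

\begin{proof}
Part (a) follows from Lemma \ref{Phi}.

(b) Let $E$ be defined over $\Qb$. The algebra $\End E$ is finite
dimensional and commutes with extension of scalars. Every idempotent of
$(\End E)\otimes\C$ is conjugate to one of $\End E$, so every summand is
defined over $\Qb$ and spreads out.

Now suppose that (\ref{frob}) holds. The idempotent completion of
$\Flat(\hat S)[1/p]$ has the Krull-Schmidt property. Being fully faithful,
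$\Phi^m$ preserves indecomposable objects and is injective on isomorphism
classes. It therefore permutes the finitely many classes of indecomposable
summands of $\hat E$, and some power of it fixes each of them.

(c) Write $\pi^*A=B\otimes\C$ with $B$ defined over $\Qb$. The sections of
$\pi_*B$ killed by the vertical derivatives form a sheaf with connection on
$S$ whose complexification is $A$. Thus $A$ is defined over $\Qb$. Spread
out so that $Y$ still meets every fiber. It now suffices to show that
$\pi^*:\Flat(\hat S)\to\Flat(\hat Y)$ is fully faithful. For this we show
that a function $h$ on $\hat Y$ killed by the vertical derivatives comes
from $\hat S$.

Working \'etale locally, we may assume that $\pi$ has a section $s$ and that
the special fibers are irreducible. Since there is no $p$-torsion, the
function $h-\pi^*s^*h$ has zero Taylor series along $s$. If it were nonzero,
we could divide it by the largest possible power of $p$ and reduce modulo
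$p$. This would give a nonzero function on a smooth irreducible variety with
zero Taylor series, which is impossible.
\end{proof}

\section{Braided fusion categories and conformal blocks}\label{categories}

In this section, we recall what we need from \cite{BK} and \cite{EGNO}. All
categories are $\C$-linear and semisimple, with finitely many simple objects
and a simple unit. A braided monoidal category has \emph{weak duals} if its
set of simple objects has an involution $\lambda\mapsto\lambda^*$ such that
$\dim\Hom(\one,\lambda\otimes\mu)=\delta_{\mu,\lambda^*}$. This is a
property of the fusion rules.

\begin{thm}[\cite{EP}, \cite{ENO}]\label{ocneanu}
A braided monoidal category with weak duals is rigid, that is, it is a
braided fusion category. There are only finitely many braided fusion
categories with given fusion rules, up to braided equivalences preserving
the labels of the simple objects.
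\end{thm}

The first assertion is due to Etingof and Penneys. The second is Ocneanu
rigidity; see \cite[\S2.7]{ENO}.

We will also use the following facts. Every fusion category $\cC$ has a
spherical cover $\tilde\cC$, whose objects are objects $X$ of $\cC$ with a
suitable isomorphism $X\to X^{**}$ \cite[Remark 3.1 and Proposition
5.14]{ENO}. Every object of $\cC$ lifts to $\tilde\cC$. A braiding of $\cC$
also lifts, and makes $\tilde\cC$ a ribbon category. The twist of a ribbon
fusion category has finite order, by Vafa's theorem
\cite[\S8.18]{EGNO}.

Let $\Conf_n$ be the variety of $n$ distinct ordered points on the affine
line. For objects $\lambda_1,\dots,\lambda_n,\mu$ of a braided category
$\cC$, the pure braid group acts on
$\Hom(\mu,\lambda_1\otimes\cdots\otimes\lambda_n)$. We denote the resulting
local system on $\Conf_n(\C)$ by $E_\cC(\lambda;\mu)$.

If $\cC$ is modular, its modular functor attaches a vector space
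$\tau_\cC(\Sigma;\lambda)$ to a surface $\Sigma$ of genus $g$ with $n$
points labeled by simple objects $\lambda_i$. The pure mapping class group
acts projectively on this space, and so acts linearly on its endomorphisms.
For $2g-2+n>0$ we thus obtain a local system $A_\cC(g;\lambda)$ on
$\mathcal{M}_{g,n}$ with fiber $\End\tau_\cC(\Sigma;\lambda)$. This is the
adjoint bundle of the projective connection on conformal blocks. The modular
functor of $\cD=\cC\boxtimes\cC^{\mathrm{rev}}$ has no anomaly, and
\begin{equation}\label{double}
\End\tau_\cC(\Sigma;\lambda)\cong
\tau_\cD(\Sigma;\lambda_1\boxtimes\lambda_1^*,\dots,
\lambda_n\boxtimes\lambda_n^*).
\end{equation}
The labels on the right have trivial twist.

Finally, we recall the construction of permutation categories by Barmeier
and Schweigert, which rests on work of Kirillov and Prince.

\begin{thm}[\cite{BS}, \cite{KP}]\label{perm}
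Let $\cD$ be a modular category whose modular functor has no anomaly, and
let $k\ge1$. There is an $S_k$-crossed braided monoidal category
$\bigoplus_{\sigma\in S_k}\cD_\sigma$ with the following properties.

\textup{(i)} The simple objects of $\cD_\sigma$ are the labelings of the
cycles of $\sigma$ by simple objects of $\cD$.

\textup{(ii)} There is an anti-equivalence $X\mapsto X^*$ with natural
isomorphisms $\Hom(\one,X\otimes Y)\cong\Hom(X^*,Y)$.

\textup{(iii)} Let $X_j\in\cD_{\sigma_j}$ be simple, with
$\sigma_1\cdots\sigma_N=1$. Let $\Sigma$ be the $k$-sheeted covering of the
sphere with monodromy $\sigma_j$ around points $z_j$, and label the points
above $z_j$ according to $X_j$. Then
$\Hom(\one,X_1\otimes\cdots\otimes X_N)=\tau_\cD(\Sigma)$, and the crossed
braidings act through the lifts of braids to the coverings.
\end{thm}

\section{Frobenius structures on conformal blocks}\label{results}

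In this section, we state our results. They are proved in Sections
\ref{genus0}--\ref{voa}.

\subsection{Conformal blocks in genus zero}

\begin{thm}\label{main0}
Let $\cC$ be a braided fusion category, and let $n\ge2$. For all objects
$\lambda_1,\dots,\lambda_n,\mu$ of $\cC$, the local system
$E_\cC(\lambda;\mu)$ on $\Conf_n$ is of Frobenius type.
\end{thm}

\begin{rema}
Suppose that $\cC$ is ribbon and the objects are simple. The proof shows
that the integer $m$ in (\ref{frob}) can be taken to be at most the number
$\nu$ of braided categories with the fusion rules of $\cC$, counted as in
Theorem \ref{ocneanu}. The finite set of excluded primes is allowed to
depend on $n$.
\end{rema}

\subsection{Conformal blocks in arbitrary genus}

\begin{thm}\label{maing}
Let $\cC$ be a modular category, let $2g-2+n>0$, and let
$\lambda_1,\dots,\lambda_n$ be simple objects. Let $S$ be a smooth variety
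over $\Qb$ carrying a family of smooth $n$-pointed curves of genus $g$. Then
the pullback of $A_\cC(g;\lambda)$ to $S$ is of Frobenius type.
\end{thm}

\subsection{Arithmetic consequences}

A \emph{$G$-function} is a series $\sum_j a_jz^j$ with coefficients in a
number field which satisfies a nonzero linear differential equation over
$\Qb(z)$ and the following growth condition. For some constant $C$, the
absolute values of the conjugates of $a_j$, and the least common denominator
of $a_0,\dots,a_j$, are at most $C^{j+1}$.

\begin{cor}\label{nilp}
The flat bundles in Theorems \ref{main0} and \ref{maing} are defined over
number fields and have nilpotent $p$-curvature at almost every prime. Their
pullbacks by $\Qb$-morphisms from open subsets of $\mathbb{P}^1$ are
$G$-connections: at each $z_0\in\Qb$ there is a fundamental solution
$Y(z-z_0)(z-z_0)^B$, where the entries of $Y$ are quotients of $G$-functions
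by powers of the variable and $B$ is a constant matrix with rational
eigenvalues.
\end{cor}

A vertex operator algebra is \emph{strongly rational} if it is simple,
self-dual, of CFT type, rational and $C_2$-cofinite.

\begin{cor}\label{fourpoint}
Let $V$ be a strongly rational vertex operator algebra. Let
$\mathcal{Y}_1,\mathcal{Y}_2$ be composable intertwining operators among
ordinary $V$-modules, and let $w_0',w_1,w_2,w_3$ be vectors in the
appropriate modules. Then
\[
\langle w_0',\mathcal{Y}_1(w_1,1)\mathcal{Y}_2(w_2,z)w_3\rangle
=\sum_{j=1}^J r_j(z)\,z^{h_j}g_j(z),
\]
where $r_j\in\C(z)$, $h_j\in\mathbb{Q}$, and the $g_j$ are $G$-functions.
The $h_j$ and $g_j$ can be chosen to depend only on the four external
modules.
\end{cor}

\section{Geometric proof in genus zero}\label{genus0}

\subsection{The moduli stacks and the sewing operation}\label{stacks}

The stacks in this section are a form of the moduli stacks of twisted curves
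used in \cite{Go1}. Fix $r\ge1$ and work over $\mathbb{Z}[1/r]$. For a
finite set $I$ with $|I|\ge2$, let $\overline M_I$ be the moduli space of
stable genus-zero curves marked by $I\sqcup\{\infty\}$. It carries the
tangent line bundles $T_i$, for $i\in I\sqcup\{\infty\}$. Its boundary is a
normal crossings divisor with smooth components $D_J$, indexed by the proper
subsets $J\subset I$ with $|J|\ge2$.

Let $X_I$ be the stack over $\overline M_I$ which classifies an $r$-th root
of each $T_i$, and an $r$-th root of each $\mathcal{O}(D_J)$ together with
its canonical section. This is a smooth proper Deligne-Mumford stack, and it
is functorial in bijections of $I$.

For $i\in I$ and another set $J$, put $I\circ_iJ=(I\setminus\{i\})\sqcup J$.
Joining the point $i$ of one curve to the point $\infty$ of another
identifies $\overline M_I\times\overline M_J$ with the divisor $D_J$ in
$\overline M_{I\circ_iJ}$. The restriction of $\mathcal{O}(D_J)$ to this
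divisor is canonically $T_i\boxtimes T_\infty$, with the zero section. So
the given roots of $T_i$ and $T_\infty$ supply a root of it. Every other
boundary divisor either misses $D_J$ or restricts to a boundary divisor of
one factor. We obtain \emph{sewing maps}
\[
\gamma_i:X_I\times X_J\longrightarrow X_{I\circ_iJ}.
\]
They satisfy the associativity and equivariance axioms of an operad, up to
canonical $2$-isomorphisms.

A configuration of points on the affine line gives a smooth marked curve.
Its tangent lines are trivialized by the coordinates $z$ and $1/z$, so we
may take all the roots to be trivial. This defines a morphism
\[
j_n:\Conf_n\longrightarrow X_{\{1,\dots,n\}}.
\]

We next describe the topology of $X_I$. Let $\widetilde M_I$ be the space of
stable curves with a ray in the tangent line at each marked point, and a ray
in the tensor product of the two tangent lines at each node. These spaces
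model the framed little disks operad \cite{KSV}. On $\widetilde M_I$, each
of the line bundles $T_i$ and $\mathcal{O}(D_J)$ has a distinguished field
of rays, and in the second case the rays contain the canonical section. Such
a bundle has a canonical $r$-th root. Hence there are maps
\begin{equation}\label{blowup}
\widetilde M_I\longrightarrow X_I(\C)
\end{equation}
which commute with sewing.

Locally on $\overline M_I$, the map (\ref{blowup}) is a product of identity
maps, maps $S^1\to B\mu_r$, and maps $[0,1)\times S^1\to[\Delta/\mu_r]$,
where $\Delta$ is the unit disk. It follows that pullback identifies the
local systems on $X_I(\C)$ with the full subcategory of local systems on
$\widetilde M_I$ on which the $r$-th power of every Dehn twist acts
trivially. The same holds for products of these spaces.

Inside $\widetilde M_I$ lies the Fulton-MacPherson compactification $F_I$ of
the space of configurations in $\C$ modulo translations and positive
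dilations. The $F_I$ form a suboperad which models the unframed little
disks. On complex points, $j_n$ factors through $F_{\{1,\dots,n\}}$.

\subsection{Sewing systems}

Fix the set $\Lambda$ of simple objects of a braided fusion category, its
fusion rules, and an integer $N\ge4$. Let $R$ be a
$\mathbb{Z}[1/r]$-algebra.

\begin{defn}
A \emph{sewing system} over $R$ consists of flat bundles $E_I(\lambda;\mu)$
on $X_{I,R}$, for $2\le|I|\le N$, $\lambda\in\Lambda^I$ and $\mu\in\Lambda$,
functorial in bijections of $I$, together with isomorphisms of flat bundles
\begin{equation}\label{sew}
\gamma_i^*E_{I\circ_iJ}(\lambda,\lambda';\mu)\cong
\bigoplus_{\kappa\in\Lambda}E_I(\lambda,\kappa;\mu)\boxtimes
E_J(\lambda';\kappa)
\end{equation}
whenever $|I\circ_iJ|\le N$. Here $\lambda$ labels $I\setminus\{i\}$,
$\lambda'$ labels $J$, and $\kappa$ labels $i$. We require that the
isomorphisms (\ref{sew}) be compatible with bijections, and that the two
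orders of performing two sewings give the same isomorphism. We also require
that the ranks of the $E_I$ with $|I|=2$ be the given fusion coefficients.
\end{defn}

A sewing system is specified by finitely many bundles and maps, subject to
finitely many identities.

\begin{lem}\label{tosystem}
Let $\cC$ be a ribbon fusion category whose twist satisfies $\theta^r=1$.
There is a sewing system over $\C$ with
$j_n^*E_{\{1,\dots,n\}}(\lambda;\mu)\cong E_\cC(\lambda;\mu)$ for
$2\le n\le N$.
\end{lem}

\begin{proof}
The genus-zero modular functor of $\cC$ gives local systems on the spaces
$\widetilde M_I$, with fibers $\Hom(\mu,\bigotimes_i\lambda_i)$ and with
compatible sewing isomorphisms \cite[Chapters 5 and 6]{BK}. A Dehn twist
acts by the twist of the tensor product of the objects it encloses, so its
$r$-th power acts trivially. By Section \ref{stacks}, the local systems and
the sewing isomorphisms descend to the stacks $X_I(\C)$. They are algebraic
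by GAGA for proper stacks \cite{PY}.
\end{proof}

\begin{lem}\label{finite}
Fix $n\le N$ and labels $\lambda,\mu$. As $E$ runs over all sewing systems
over $\C$, the flat bundles $j_n^*E_{\{1,\dots,n\}}(\lambda;\mu)$ have
regular singularities and fall into at most $\nu$ isomorphism classes, where
$\nu<\infty$ is the number of braided categories with the given fusion
rules.
\end{lem}

\begin{proof}
Regularity can be tested on curves. A map from a curve to $\Conf_n$ extends,
after a finite base change, to a map from the complete curve to the proper
stack $X_{\{1,\dots,n\}}$. The connection then extends without poles, so it
is regular.

Pull the system back to the spaces $F_I$. The fibers of the local systems on
$F_{\{1,2\}}$ define a tensor product on the semisimple category with simple
objects $\Lambda$. The fundamental groupoids of the $F_I$, based at the
maximally degenerate real configurations, form the operad of parenthesized
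braids. This operad is generated by an associator and a braiding, subject to
the pentagon and hexagon relations \cite[Chapter 6]{Fr}. Since $N\ge4$,
parallel transport and (\ref{sew}) therefore make the tensor product
associative and braided. Moreover the local system on $F_I$ is the one
determined by this associator and braiding.

By the fusion rules, $\one\otimes\one\cong\one$, and tensoring with $\one$
on either side is an equivalence. So $\one$ is a unit object
\cite[\S2.1]{EGNO}. We have obtained a braided monoidal category $\cC'$ with
the given fusion rules, and the monodromy of our bundle is that of
$E_{\cC'}(\lambda;\mu)$. The lemma now follows from Theorem \ref{ocneanu}.
\end{proof}

\subsection{Descent to a number field}

\begin{lem}\label{descent}
In the situation of Lemma \ref{tosystem}, fix $n$, $\lambda$ and $\mu$.
There is a sewing system over $\Qb$ for which the complexification of
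$j_n^*E_{\{1,\dots,n\}}(\lambda;\mu)$ is isomorphic to
$E_\cC(\lambda;\mu)$.
\end{lem}

\begin{proof}
The system of Lemma \ref{tosystem} is defined over a finitely generated
$\Qb$-subalgebra of $\C$. We may assume that the spectrum $T$ of this
subalgebra is smooth. Let $\eta\in T(\C)$ be the point given by its
inclusion in $\C$. For $t\in T(\C)$, let $G_t$ be the flat bundle on
$\Conf_n$ obtained from the system specialized at $t$. Thus
$G_\eta\cong E_\cC(\lambda;\mu)$.

The monodromy of $G_t$ depends continuously on $t$ in local trivializations.
By Lemma \ref{finite} it lies in finitely many conjugacy classes, each of
which is locally closed. Hence the isomorphism class of $G_t$ is constant on
some nonempty open set $U\subset T(\C)$ in the classical topology.

Both $T(\Qb)$ and the orbit of $\eta$ under $\mathrm{Aut}(\C/\Qb)$ are dense
in $T(\C)$. Choose $t_0\in U\cap T(\Qb)$ and
$\sigma\in\mathrm{Aut}(\C/\Qb)$ with $\sigma\eta\in U$. Applying
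$\sigma^{-1}$ to an algebraic isomorphism $G_{\sigma\eta}\cong G_{t_0}$
gives $G_\eta\cong G_{t_0}$. So the system specialized at $t_0$ has the
required property.
\end{proof}

\subsection{Proof of Theorem \ref{main0}}

\begin{proof}
By Lemma \ref{closure}(a) we may assume that the objects are simple. Lift
the $\lambda_i$ to simple objects $\tilde\lambda_i$ of the spherical cover
$\tilde\cC$. Then $E_\cC(\lambda;\mu)$ is the direct sum of the local
systems $E_{\tilde\cC}(\tilde\lambda;\tilde\mu)$ over the simple lifts
$\tilde\mu$ of $\mu$. So we may also assume that $\cC$ is ribbon.

Choose $r$ with $\theta^r=1$, and let $N=\max(n,4)$. Take the sewing system
of Lemma \ref{descent}, and spread it out over $\mathcal{O}_K[1/M]$ with
$2r$ dividing $M$. Let $\p$ be an unramified prime not dividing $M$, and let
$W$ be the completion of $\mathcal{O}_K$ at $\p$. We obtain a sewing system
$E$ over $W$. Put $G=j_n^*E_{\{1,\dots,n\}}(\lambda;\mu)$.

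The definition of a sewing system involves only pullbacks, direct sums and
tensor products. By Lemma \ref{Phi}, applying $\Phi^a$ to all the bundles
and all the isomorphisms gives a sewing system on the formal stacks
$\hat X_I$, for every $a\ge0$. The ranks do not change.

The stacks $X_I$ and their products are proper over $W$. By the Grothendieck
existence theorem \cite{Ol}, the new bundles and maps are therefore
algebraic. So are the connections, since a connection is a linear splitting
of the sequence of first-order jets. We thus have sewing systems $E^{(a)}$
over $W$. The flat bundles
$G^{(a)}=j_n^*E^{(a)}_{\{1,\dots,n\}}(\lambda;\mu)$ satisfy
\begin{equation}\label{iterates}
\widehat{G^{(a)}}\cong\Phi^a\hat G.
\end{equation}

Choose an embedding of $W$ in $\C$. By Lemma \ref{finite}, there are
$0\le a<b\le\nu$ such that $G^{(a)}$ and $G^{(b)}$ become isomorphic over
$\C$. The space of horizontal homomorphisms between them commutes with
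extension of the ground field, and the isomorphisms form a Zariski open
subset of it. Hence $G^{(a)}$ and $G^{(b)}$ are already isomorphic over the
infinite field $W[1/p]$. By (\ref{iterates}),
\[
\Phi^a\hat G\cong\Phi^a(\Phi^{b-a}\hat G)
\qquad\text{in }\Flat(\widehat{\Conf}_n)[1/p].
\]
Since $\Phi$ is fully faithful, $\hat G\cong\Phi^{b-a}\hat G$ in this
category.
\end{proof}

\section{Branched coverings and the proof in arbitrary genus}\label{genusg}

We first express the conformal blocks of a branched covering in terms of an
ordinary braided fusion category.

\begin{lem}\label{gauge}
In the situation of Theorem \ref{perm}\textup{(iii)}, there are a braided
fusion category $\cB$, objects $\beta_1,\dots,\beta_N,\beta_0$ of $\cB$, and
a subgroup $P$ of finite index in the pure braid group with the following
property. The elements of $P$ lift to $\Sigma$, fixing the points above
$z_1,\dots,z_N,\infty$, and the resulting representation $\tau_\cD(\Sigma)$
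of $P$ is a direct summand of the restriction of $E_\cB(\beta;\beta_0)$.
\end{lem}

\begin{proof}
Let $\cB$ be the category of $S_k$-equivariant objects in
$\bigoplus_\sigma\cD_\sigma$. It is braided and semisimple, with finitely
many simple objects. Property (ii) of Theorem \ref{perm} passes to $\cB$ on
taking invariants. Thus $\cB$ has weak duals, and it is a braided fusion
category by Theorem \ref{ocneanu}.

For an object $X$, let $\Ind X=\bigoplus_{h\in S_k}h(X)$, with its natural
equivariant structure. Put $\beta_j=\Ind X_j$ and $\beta_0=\Ind\one$. By
adjunction,
\[
\Hom_\cB(\beta_0,\beta_1\otimes\cdots\otimes\beta_N)=
\bigoplus_{h_1,\dots,h_N\in S_k}
\Hom\bigl(\one,h_1(X_1)\otimes\cdots\otimes h_N(X_N)\bigr).
\]
The braiding of $\cB$ is the crossed braiding followed by the equivariant
structure. So the pure braid group permutes these finitely many summands.
The stabilizer of the summand with all $h_j=1$ acts on it by crossed
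braidings. The lemma follows from property (iii), after passing to a further
subgroup of finite index to fix the stated points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maing}]
We may assume that $S$ is connected. Let $\varpi:\mathcal{X}\to S$ be the
family, with sections $x_1,\dots,x_n$, and let $A$ be the pullback of
$A_\cC(g;\lambda)$ to $S$. The line bundle
\[
L=\omega_{\mathcal{X}/S}(x_1+\cdots+x_n)^{\otimes3}
\]
has degree $k=3(2g-2+n)\ge2g+1$ on the fibers. It is therefore relatively
very ample, and $\varpi_*L$ is a vector bundle whose formation commutes with
base change.

Let $Y$ be the open subset of the total space of $(\varpi_*L)^{\oplus2}$
formed by the pairs $(s_0,s_1)$ with no common zero for which the function
$f=s_0/s_1$ has the following property: it has $2k+2g-2$ distinct critical
values, and these together with $f(x_1),\dots,f(x_n)$ are
$N=2k+2g-2+n$ distinct finite points. By the existence of Lefschetz pencils,
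$Y$ meets every fiber. Let $\pi:Y\to S$ be the projection. Ordering the
critical values gives a connected finite \'etale covering $Y'\to Y$ and a
morphism $b:Y'\to\Conf_N$.

Choose a base point of $Y'(\C)$, and let $f:\Sigma\to\mathbb{P}^1$ be the
corresponding covering. Let $\cD=\cC\boxtimes\cC^{\mathrm{rev}}$. Label
$x_i$ by $\lambda_i\boxtimes\lambda_i^*$, and label all other points above
the $N$ special values by the unit object. Points labeled by the unit may be
forgotten. So (\ref{double}) identifies $\tau_\cD(\Sigma)$ with the fiber of
$A$, compatibly with mapping classes.

The monodromy of the family of curves along a loop in $Y'$ is a lift of the
image of that loop under $b$. On a subgroup of finite index in $\pi_1(Y')$,
this image lies in the group $P$ of Lemma \ref{gauge} and the lift fixes the
points above $\infty$. Let $Y''\to Y'$ be the corresponding finite \'etale
covering, which is defined over $\Qb$. On $Y''$, the pullback of $A$ is a
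direct summand of the pullback of $E_\cB(\beta;\beta_0)$. It is therefore of
Frobenius type, by Theorem \ref{main0} and Lemma \ref{closure}(a),(b).

If $u:Y''\to Y$ is the composite covering, then $\pi^*A$ is a direct summand
of $u_*u^*\pi^*A$. Hence $\pi^*A$ is of Frobenius type. By Lemma
\ref{closure}(c), so is $A$.
\end{proof}

\section{Nilpotent $p$-curvature and $G$-functions}\label{curvature}

We now prove Corollary \ref{nilp}. The argument, which goes back to Dwork,
applies to any flat bundle $E$ of Frobenius type.

\begin{proof}
Fix a prime at which (\ref{frob}) holds. Work on an affine chart with
\'etale coordinates $x_i$ which are units, and with a basis $e_l$ of
$\hat E$. Let $\|\cdot\|$ be the $p$-adic norm on sections. Let $R(E)$ be
the supremum of the $\rho\in(0,1)$ such that
\[
\|\nabla^\alpha e_l/\alpha!\|\,\rho^{|\alpha|}\longrightarrow0
\qquad(|\alpha|\to\infty)
\]
for every $l$. This is the generic radius of convergence. It depends only on
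the isomorphism class of $\hat E$ after inverting $p$. Since the connection
is integral, $R(E)\ge|p|^{1/(p-1)}>|p|$.

Take $\phi^*x_i=x_i^q$. The Taylor series of $\Phi E$, in variables $t_i$,
is obtained from that of $E$ by applying $\phi^*$ to the coefficients and
replacing $t_i$ by $(x_i+t_i)^q-x_i^q$. For $|t_i|\le\rho<1$, the latter
has norm at most $\max(|p|\rho,\rho^q)$. It follows that
$R(\Phi E)\ge R(E)^{1/q}$. By (\ref{frob}),
\[
R(E)=R(\Phi^mE)\ge R(E)^{1/q^m},
\]
and so $R(E)=1$.

Write $\nabla_i=\nabla_{\partial/\partial x_i}$, and choose $\rho$ with
$|p|^{1/(p-1)}<\rho<1$. Then $\|\nabla_i^je_l\|\le C|j!|\rho^{-j}$ for some
constant $C$, and this tends to zero. Modulo $p$, the operators $\nabla_i^p$
are the components of the $p$-curvature. They are linear over functions and
commute with one another, and we have just seen that a power of each kills
the basis. Thus the $p$-curvature is nilpotent.

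Finally, a pullback to an open subset of $\mathbb{P}^1$ is again of
Frobenius type. Its generic radius $R_\p$ is positive at every prime and
equals $1$ at almost every prime. Hence it satisfies Bombieri's condition
$\sum_\p\log(1/R_\p)<\infty$. By the theorems of Bombieri and Andr\'e, a
system over $K(z)$ satisfying this condition has fundamental solutions of
the stated form; see \cite[Chapters IV and V]{An} and
\cite[Chapter VII]{DGS}.
\end{proof}

\section{Four-point functions of vertex operator algebras}\label{voa}

We conclude with the proof of Corollary \ref{fourpoint}.

\begin{proof}
By work of Huang \cite{H1}, \cite{H2}, the ordinary $V$-modules form a
modular category $\cC$. Products of intertwining operators converge and
extend to multivalued analytic functions, and their analytic continuation is
given by the braiding and associativity isomorphisms of $\cC$.

Let $W_0,\dots,W_3$ be the external modules. Let $E$ be the pullback of the
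dual of $E_\cC(W_1,W_2,W_3;W_0)$ to $\mathbb{P}^1\setminus\{0,1,\infty\}$
under $z\mapsto(1,z,0)$. Its local horizontal sections $e$ correspond to
linear combinations of products of two intertwining operators. Evaluating on
the fixed vectors $w_0',w_1,w_2,w_3$ commutes with analytic continuation.
Therefore the four-point function has the form $\langle s,e\rangle$, where
$s$ is a single-valued holomorphic section of the dual of $E$.

By the associativity and commutativity of intertwining operators, each of
these functions has, at $0$, $1$ and $\infty$, a convergent expansion in
powers of the local coordinate with exponents bounded below. So $s$ has
moderate growth, and it is algebraic by \cite{De}. The four-point function
is thus a $\C(z)$-linear combination of the entries of a fundamental
solution of $E$ at $z=0$.

By Theorem \ref{main0} and Lemma \ref{closure}(a), the bundle $E$ is of
Frobenius type. Section \ref{curvature} therefore gives a fundamental
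solution $Y(z)z^B$ as in Corollary \ref{nilp}. The monodromy at $0$ has
finite order, so $B$ is diagonalizable and no logarithms occur. This gives
the stated expression.
\end{proof}

\end{document}
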